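\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\title{Embedding All Likely Graphs into a Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of finding many spanning graphs in the same random graph. Fix $\eps>0$ and let $p=p(n)$. We prove that with high probability $G_{n,p}$ contains simultaneously every $n$-vertex graph whose own threshold is at most $n^{-\eps}p$. Nothing is assumed about the degrees or the structure of these graphs. Consequently, for every family of graphs, the threshold for universality equals the largest expectation threshold of a member, up to a factor $n^{o(1)}$. For example, the threshold for containing all spanning $d$-degenerate graphs of maximum degree $\Delta$ is $(\Delta/n)^{1/d}n^{o(1)}$ throughout the range $2d\le\Delta\le n-d$.
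\end{abstract}

\section{Introduction}

The binomial random graph $G_{n,p}$ has vertex set $[n]=\{1,\dots,n\}$, and its edges are present independently with probability $p$. An event holds \emph{with high probability} (whp) if its probability is $1-o(1)$. One of the oldest questions about this model asks which graphs it is likely to contain.

For a single graph the answer is now known up to a logarithm. Let $H$ have at most $n$ vertices. Its \emph{threshold} $p_c(H)$ is the least $p$ for which $G_{n,p}$ contains a copy of $H$ with probability at least $1/2$. Its \emph{expectation threshold} $p_E(H)$ is the least $p$ for which every subgraph of $H$ has at least $1/2$ copies in expectation. Clearly $p_E(H)\le p_c(H)$, and Kahn and Kalai \cite{KK} conjectured that $p_c(H)=O(p_E(H)\log n)$. Following the breakthroughs \cite{FKNP,PP}, Dubroff, Kahn and Park \cite{DKP} proved that
\begin{equation}\label{eq:KK}
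p_c(H)=O(p_E(H)\log^3n),
\end{equation}
and the recent preprint \cite{OAI} proves the conjecture itself.

Much less is known if we ask for many graphs at once. A graph is \emph{universal} for a family $\mathcal F$ if it contains a copy of each member of $\mathcal F$. For spanning graphs a union bound is usually useless: the family may have $n^{\Theta(n)}$ members, while $G_{n,p}$ has an isolated vertex with probability at least $(1-p)^n$. Nevertheless, in the cases which have been studied, containing all the members is believed to be about as hard as containing the hardest one. The best known instance is the following conjecture of Ferber, Luh and Nguyen \cite{FLN}, in which the hardest member is a $K_{\Delta+1}$-factor.

\begin{conjecture}\label{conj}
For fixed $\Delta$ and $p\gg(n^{-1}\log^{1/\Delta}n)^{2/(\Delta+1)}$, whp $G_{n,p}$ is universal for the $n$-vertex graphs of maximum degree at most $\Delta$.
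\end{conjecture}

Universality at $p=n^{-1/\Delta+o(1)}$ was proved in \cite{ACKRRS} for almost-spanning graphs and in \cite{DKRR} for spanning graphs. These exponents were improved to $1/(\Delta-1)$ in \cite{CFNS} and to $1/(\Delta-1/2)$ in \cite{FN}, respectively. The case $\Delta=2$ was settled in \cite{FKL}, and bounded degree trees were handled by Montgomery \cite{Mon} (see also \cite{CLZ}). The work closest to ours is due to Campos, Morris, Morris and Riordan \cite{CMMR}. Using a container theorem of Campos and Cheng \cite{CC}, they proved universality at $p=n^{-1/\lambda+o(1)}$ for spanning graphs of bounded degree and $2$-density at most $\lambda$. This gives the exponent $2/(\Delta+2)$ in Conjecture \ref{conj}, and the optimal exponent $1/d$ for $d$-degenerate graphs of bounded degree. They also showed that a conjecture from \cite{CC} would give the exponent $2/(\Delta+1)$.

All these results concern graphs of small degree, whereas the Kahn--Kalai conjecture applies to every graph. This suggests the following general problem.

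\begin{problem}\label{prob}
Let $\mathcal F$ be an arbitrary family of graphs on $n$ vertices. For which $p$ is $G_{n,p}$ universal for $\mathcal F$?
\end{problem}

We solve Problem \ref{prob} up to a factor $n^{o(1)}$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every $p=p(n)$, whp $G_{n,p}$ contains simultaneously all graphs $H$ on $n$ vertices with $p_c(H)\le n^{-\eps}p$.
\end{theorem}

By \eqref{eq:KK} and Markov's inequality, the exponent in every universality problem can therefore be read off from a first moment calculation.

\begin{corollary}\label{cor:all}
Let $\eps>0$, let $\mathcal F$ be any family of $n$-vertex graphs, not all edgeless, and let $p^*=\max_{H\in\mathcal F}p_E(H)$. Then whp $G_{n,p}$ is universal for $\mathcal F$ if $p\ge n^{\eps}p^*$, and whp it is not if $p\le n^{-\eps}p^*$.
\end{corollary}

Here is an example in which the maximum degree enters the answer.

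\begin{corollary}\label{cor:deg}
Fix $d\ge1$ and let $2d\le\Delta=\Delta(n)\le n-d$. The threshold for $G_{n,p}$ to be universal for the $n$-vertex $d$-degenerate graphs of maximum degree at most $\Delta$ is $(\Delta/n)^{1/d}n^{o(1)}$.
\end{corollary}

\begin{remark}
Together with \cite{FKNP}, Theorem \ref{thm:main} gives the exponent of Conjecture \ref{conj}, but not its logarithmic factor. We do not know whether $n^{\eps}$ can be replaced by a power of $\log n$ in Theorem \ref{thm:main}. Most of the proof deals with difficulties which arise only when $H$ is spanning and has vertices of polynomially large degree.
\end{remark}

{\bf Outline of the proof.} We follow the two-round scheme of \cite{CMMR}. We fix a typical first random graph, and show that a second one completes a copy of a given $H$ with a probability high enough for a union bound. If this failed, there would be a sparse family of forbidden subgraphs, one of which occurs in every completion (Section \ref{sec:cover}). The local lemma avoids this family, provided that we first use the first graph to take care of a small set of heavy vertices.

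There are three obstacles. First, the part of $H$ which we have to embed for this purpose may itself be large and complicated. We embed it by an induction on its size (Section \ref{sec:low}). Second, the vertices of large degree have to be embedded before the others. After that, a given vertex of the host can be used by only a few vertices of $H$, and possibly by none. We therefore place a sparse set of them at random, in such a way that their images behave as if they were independent of the host (Sections \ref{sec:par} and \ref{sec:high}). Third, a heavy vertex which we have already used may be needed later for another part of $H$. We show that $H$ has many small sets which can be duplicated at almost no cost (Section \ref{sec:twin}). We embed both duplicates, only one of which uses the heavy vertex, and decide at the end which one to keep.

\subsection{Notation}

For vertex sets $S,A$ of a graph $F$ and $b>0$, let $e(S)$ be the number of edges inside $S$, and let
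\[
\delta_b(S\mid A)=|S\setminus A|-b\big(e(S\cup A)-e(A)\big).
\]
We say that $A$ is \emph{$b$-closed} in $F$ if $\delta_b(S\mid A)\ge0$ for all $S$. A \emph{rooted graph} is a graph $F$ with a set $Q$ of roots, and its other vertices are \emph{free}. We write $\delta_b(F)=\delta_b(V(F)\mid Q)$, and call $F$ \emph{$b$-safe} if $Q$ is $b$-closed.

Let $\psi$ be an injection from $A$ into a graph $G$. An \emph{embedding of $S$ over $\psi$} is an injective extension of $\psi$ to $A\cup S$ which maps each edge of $F[A\cup S]$ not contained in $A$ to an edge of $G$. By its image and its edges we mean only the new vertices and edges.

A \emph{down-set} is a family $\cD$ of sets which is closed under taking subsets. A \emph{cover} for $\cD$ is a family $\cC$ of nonempty sets such that every set outside $\cD$ contains a member of $\cC$. We write $w_q(\cC)=\sum_{C\in\cC}q^{|C|}$, and identify graphs on $[n]$ with their edge sets.

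\section{Auxiliary results}

Throughout this section we fix irrational numbers
\[
0<\alpha<b_7<b_6<\dots<b_0<\beta .
\]
We write $\delta=\delta_\alpha$, and let $\cH$ be the family of $n$-vertex graphs $H$ with $p_c(H)\le n^{-\beta}$. We then choose constants
\[
\theta\gg\gamma\gg1/g\gg1/r\gg\eta>0,
\]
each sufficiently small in terms of the exponents and of the preceding constants, and put $D=n^\eta$. The word ``bounded'' and the asymptotic notation allow dependence on all these constants, but never on $H$. We always assume that $n$ is large.

\subsection{Probability estimates and a matching theorem}

\begin{theorem}[Janson \cite{Jan}]\label{janson}
Let $N$ count the edge sets $E_i$, from a given list, which lie in $G_{n,p}$. Let $\bar\Delta=\sum p^{|E_i\cup E_j|}$, summed over all ordered pairs with $E_i\cap E_j\ne\emptyset$, including $i=j$. Then $\P[N\le\E N/2]\le\exp(-(\E N)^2/8\bar\Delta)$.
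\end{theorem}

\begin{theorem}[Kim and Vu \cite{KV}]\label{kimvu}
Let $\Sigma$ be a multilinear polynomial of bounded degree, with nonnegative coefficients, in $n^{O(1)}$ independent indicator variables. Suppose that each of its partial derivatives of order at least one has expectation at most $E'$. Then with probability $1-n^{-\omega(1)}$ we have $|\Sigma-\E\Sigma|\le n^{o(1)}\sqrt{E'\max(E',\E\Sigma)}$.
\end{theorem}

The next statement is a form of Spencer's theorem \cite{Spe}. It follows from Theorem \ref{kimvu}, as every derivative is polynomially smaller than the mean.

\begin{theorem}\label{spencer}
Let $b>0$ be irrational, let $p=\Theta(n^{-b})$, and let $F$ be a fixed $b$-safe rooted graph. Assign to each free vertex a set of $\Omega(n)$ allowed images. Then whp every injection of the roots has $\Theta(n^{\delta_b(F)})$ allowed embeddings of $F$ over it in $G_{n,p}$.
\end{theorem}

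We use the local lemma for random injections in the following form. It follows from the usual asymmetric form, because a random injection extends a given map on $v$ points with probability at most $(e/|Y|)^v$.

\begin{theorem}[Lu and Sz\'ekely \cite{LS}]\label{lll}
Let $|P|\le|Y|$, and consider a list of injections from nonempty subsets of $P$ to $Y$. Give weight $(e^2/|Y|)^v$ to those whose domain has size $v$. If each element of $P$ and each element of $Y$ is involved in maps of total weight at most $1/4$, then some injection $P\to Y$ extends no map from the list.
\end{theorem}

\begin{theorem}[Campos and Samotij {\cite[Proposition 1.1]{CS}}]\label{cs}
Let $\mathcal A$ be a $k$-uniform hypergraph and let $p<1/4k$. Suppose that a $p$-random set of vertices contains no edge with probability at least $e^{-K}$. Then there is a family $\cC$ of nonempty sets with $w_{p/4k^2}(\cC)\le8K$ such that every edge of $\mathcal A$ contains a member of $\cC$.
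\end{theorem}

Finally, as in \cite{CFNS,FLN}, we need a Hall-type theorem.

\begin{theorem}[Aharoni and Haxell \cite{AH}]\label{ah}
Let $(\mathcal L_v)_{v\in U}$ be $s$-uniform hypergraphs. If $\bigcup_{v\in I}\mathcal L_v$ has a matching with more than $s(|I|-1)$ edges for each nonempty $I\subseteq U$, then one can choose pairwise disjoint edges, one from each $\mathcal L_v$.
\end{theorem}

\subsection{Closed sets and patterns}

We use closures in the manner of Shelah and Spencer \cite{SS}. The function $\delta_b(\,\cdot\mid\emptyset)$ is submodular. Hence among the supersets of $S$ which minimize it there is a smallest one, denoted $\cl_b(S)$. This set is $b$-closed and lies in every $b$-closed superset of $S$. If $b$ is irrational, it is the only minimizer.

Closedness is transitive: if $A$ is $b$-closed in $F[A']$ and $A'$ is $b$-closed in $F$, then $A$ is $b$-closed in $F$. In particular, let $A$ and $S$ be disjoint, with $A$ and $A\cup S$ both $b$-closed. Then $A\cup S'$ is $b$-closed for every union $S'$ of components of $F[S]$.

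For $b'<b$ we have
\begin{equation}\label{eq:slack}
\delta_{b'}(S\mid A)=(1-b'/b)\,|S\setminus A|+(b'/b)\,\delta_b(S\mid A).
\end{equation}
So a $b$-closed set $A$ is $b'$-closed. Moreover, $\cl_{b'}(A\cup S)\setminus A$ has at most $|S|/(1-b'/b)$ vertices, and each of its components meets $S$. Note also that any set $S$ disjoint from $A$ sends at most $|S|/b$ edges to $A$.

\begin{lemma}\label{far}
Let $b'<b$, and let $r$ be large in terms of $b$, $b'$ and $m$. Let $K_1,K_2,\dots$ be sets of size at most $m$ at pairwise distance more than $r$ in $F-A$. If $A$ and all the sets $A\cup K_i$ are $b$-closed, then $A^+=A\cup\bigcup_iK_i$ is $b'$-closed.
\end{lemma}

\begin{proof}
It suffices to consider a connected set $S$ disjoint from $A^+$. Say it is adjacent to $j$ of the sets $K_i$. If $j\le1$ then $\delta_b(S\mid A^+)\ge0$. Otherwise $|S|\ge jr/3$, and $\delta_b(S\mid A^+)\ge-jm$ because $A$ is $b$-closed. Now apply \eqref{eq:slack}.
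\end{proof}

A \emph{pattern} is a rooted graph whose roots are elements of $[n]$, and which has at most $n$ free vertices, each of degree at most $D$. We always delete edges between roots, and then isolated roots. Copies and embeddings of patterns are labelled and fix the roots. A \emph{piece} of a pattern is a component of its free part, together with the edges from this component to the roots.

\begin{definition}
A pattern $J$ is \emph{$b$-good} if it is $b$-safe and every pattern $\tau$ with one piece and $v$ free vertices has at most $D^{2v}n^{\delta_b(\tau)}$ copies in $J$.
\end{definition}

A \emph{placement} is an injection from some of the free vertices to elements of $[n]$ which are not roots. It leaves a new pattern, in which the images of these vertices are roots. Observe that
\begin{equation}\label{eq:inherit}
\text{if $J$ is $b$-good, $b'\le b$ and the new pattern is $b'$-safe, then it is $b'$-good.}
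\end{equation}
Indeed, a pattern $\tau$ containing a new root has at most $D^v$ copies, and the copies of any other $\tau$ are copies in $J$.

\begin{lemma}\label{sparse}
Every $H\in\cH$ has the following properties.
\begin{enumerate}[(i)]
\item The empty set is $b_0$-closed in $H$.
\item For $b\in\{b_0,\dots,b_7\}$, each bounded $b$-safe rooted graph $F$ has $O(n^{\delta_b(F)})$ copies in $H$ with prescribed roots.
\item Every $b_4$-safe pattern obtained from a subgraph of $H$, by sending some of its vertices injectively to $[n]$, is $b_5$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds since $n^{|S|-\beta e(S)}\ge1/2$ for all $S$. By Theorem \ref{spencer}, whp $G_{n,n^{-\beta}}$ satisfies (ii), so $H$ is a subgraph of a graph satisfying (ii). For (iii), let $\tau$ have a copy in the pattern. If $e(\tau)\le1/(b_4-b_5)$, use (ii). Otherwise $\delta_{b_5}(\tau)\ge1$, and $\tau$ has at most $nD^v$ copies.
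\end{proof}

\subsection{Finding a sparse cover}\label{sec:cover}

The next lemma is a weak form of \cite[Conjecture 1.3]{CC}. Its proof adapts the switching argument of Park and Pham \cite{PP}. The idea of passing to a down-set in which every member is likely comes from \cite{CS,CC}.

\begin{lemma}\label{cover}
Fix $c>0$ and $0<\xi<a-\alpha$. Let $K\ge1$, and let $\cD$ be a down-set of graphs with $\P[G_{n,cn^{-\alpha}}\in\cD]\ge e^{-K}$. Then there is a cover $\cC$ for $\cD$ with $w_{n^{-a}}(\cC)\le Kn^{-\xi}$.
\end{lemma}

\begin{proof}
Let $N=\binom n2$, $p=cn^{-\alpha}$ and $q=n^{\xi-a}$, so that $q\le pN^{-\nu}$ for a constant $\nu\in(0,1)$. It is enough to find a cover with $w_q(\cC)\le K$. Let $\mu_t$ be the law of $G_{n,1-e^{-t}}$. The union of independent samples from $\mu_t$ and $\mu_{t'}$ has law $\mu_{t+t'}$. For a down-set $\cE$ write $\cE/W=\{S:S\cup W\in\cE\}$.

Put $k=\lceil\log^2N\rceil$, $t_i=p(1-i/2k)$, $\ell_0=N$ and $\ell_{i+1}=\lfloor(1-\nu/10)\ell_i\rfloor$. Let $m<k$ be the first index with $\ell_m\le\log N$. Put $K_0=K$ and $K_{i+1}=(K_i+2)/(1-1/k)$. Starting from $\cD_0=\cD$, we construct down-sets $\cD_i$ with $\mu_{t_i}(\cD_i)\ge e^{-K_i}$, and families $\cU_i$ with $w_q(\cU_i)\le1/N$. Every set of size at most $\ell_i$ outside $\cD_i$ will either lie in $\cU_i$ or contain a set of size at most $\ell_{i+1}$ outside $\cD_{i+1}$.

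Given $\cD_i$, write $t=t_{i+1}$. For $W\in\cD_i$ let $f(W)$ be the maximum of $\mu_t(\cE)/\mu_{t/k}(\cE)$ over nonempty down-sets $\cE\subseteq\cD_i/W$, and let $\cE_W$ attain it. Since $\mu_t(\cE)\le\mu_{t/k}(\cE)^k$,
\begin{equation}\label{eq:f}
\mu_t(\cD_i/W)\le f(W)\le\mu_t(\cE_W)^{1-1/k}.
\end{equation}
Let $\emptyset\ne T\in\cE_W$. The members of $\cE_W$ not containing $T$ form a down-set, whose ratio is at most $f(W)$. So the members containing $T$ have ratio at least $f(W)$. Their $\mu_t$-measure is $(1-e^{-t})^{|T|}\mu_t(\cE_W/T)$, and $1-e^{-t}\le k(1-e^{-t/k})$. Hence
\begin{equation}\label{eq:lip}
f(W\cup T)\ge k^{-|T|}f(W).
\end{equation}

Choose $W\in\cD_i$ with probability $\pi(W)$ proportional to $\mu_{p/2k}(W)f(W)$. By \eqref{eq:f} the normalizing sum is at least $e^{-K_i}$, so $f(W)\ge e^{-K_i-2}$ with probability at least $1-e^{-2}$. Let $\cU(W)$ consist of the sets $S\notin\cD_i$ of size at most $\ell_i$, all of whose subsets of size at most $\ell_{i+1}$ lie in $\cE_W$. For such $S$, every $S'\subseteq W\cup S$ with $S'\notin\cD_i$ satisfies $|S'\setminus W|>\ell_{i+1}$. In particular we may choose $T\subseteq S\setminus W$ of size $\ell_{i+1}$. By \eqref{eq:lip}, the set $W'=W\cup T$ satisfies $\pi(W')\ge(p/2k^2)^{\ell_{i+1}}\pi(W)$.

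We count the pairs $(W,S)$ which lead to a given $W'$. Let $d=\ell_i-\ell_{i+1}$. There are at most $(N+1)^d$ choices for $S\setminus T$, and this determines $W\cup S$. Fix $S'\subseteq W\cup S$ outside $\cD_i$ with $|S'|\le\ell_i$. Then $|S\setminus S'|<d$, so there are at most $2^{\ell_i}(N+1)^d$ choices for $T$, which determines the pair. As $\ell_i>\log N$,
\[
\E\,w_q(\cU(W))\le2^{\ell_i}(N+1)^{2d}(2k^2N^{-\nu})^{\ell_{i+1}}\le1/2N .
\]
So some $W$ has both $w_q(\cU(W))\le1/N$ and $f(W)\ge e^{-K_i-2}$. By \eqref{eq:f} we may take $\cU_i=\cU(W)$ and $\cD_{i+1}=\cE_W$.

Finally, $K_m=O(kK)$ and $t_m\ge p/2$. For each $j\le\log N$, apply Theorem \ref{cs} with density $p/(5\log N)$ to the $j$-element sets outside $\cD_m$. The resulting families have total $q$-weight at most $KN^{-\nu+o(1)}$. Together with the $\cU_i$ they form the required cover.
\end{proof}

\subsection{Embedding the parts of small degree}\label{sec:low}

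Let $Z$ be a set consisting of free vertices of a pattern and elements of $[n]$. A placement \emph{clears} $Z$ if it places every free vertex in $Z$, as well as all free neighbours of every vertex which it sends into $Z$. Our first lemma is a rooted version of the local lemma step of \cite{CMMR}.

\begin{lemma}\label{complete}
Fix $c>0$ and $a<b'\le b$ with $D^6\le n^{b'-a}$. For every $b$-good pattern $J$ and every family $\cC$ of nonempty graphs on $[n]$ there is a set $Z$, with $|Z|\le w_{n^{-a}}(\cC)$, for which the following holds. Suppose that a placement clears $Z$ and leaves a $b'$-safe pattern $J'$ with set of free vertices $P'$. Let $Y\subseteq[n]$ avoid $Z$, the roots of $J$ and the image of the placement, and let $|Y|\ge\max(cn,|P'|)$. Then some injection $P'\to Y$ maps $J'$ to a graph containing no member of $\cC$.
\end{lemma}

\begin{proof}
Let $q=n^{-a}/4$. For $u\in[n]$ and for a free vertex $y$ put
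\[
w(u)=\sum_{C\in\cC:\,u\in V(C)}q^{e(C)},\qquad w(y)=\sum_{C\in\cC}q^{e(C)}\sum_\tau\pi_\tau(y).
\]
Here $\tau$ runs over the pieces of $C$, rooted at the roots of $J$, and $\pi_\tau(y)$ is the proportion of the copies of $\tau$ in $J$ which contain $y$ (zero if there are none). These numbers sum to at most $\sum_C4e(C)q^{e(C)}\le w_{n^{-a}}(\cC)$. Let $Z=\{z:w(z)\ge1\}$.

Now regard each $C\in\cC$ whose vertices are roots of $J'$ or lie in $Y$ as a pattern, ignoring those with an edge between two roots. We forbid the inverse of every copy of $C$ in $J'$, and apply Theorem \ref{lll}. A piece $\tau$ with $v$ free vertices has $v\le2e(\tau)$, so
\[
D^{2v}n^{\delta_{b'}(\tau)}(e^2/cn)^v\le(q/100D)^{e(\tau)} .
\]
By \eqref{eq:inherit}, the maps coming from $C$ therefore have total weight at most $(q/100D)^{e(C)}$. The maps involving a given $u\in Y$ have weight at most $w(u)/100\le1/100$.

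Consider the maps involving $y\in P'$, and let $\tau$ be the piece containing the image of $y$. Those for which $\tau$ has no new root have weight at most $w(y)/100\le1/100$. Otherwise $C$ contains a new root, which is the image of a vertex at some distance $j\le e(C)$ from $y$ in the free part of $J$. There are at most $D^j$ such roots, and none lies in $Z$. So these maps have weight at most $\sum_{j\ge1}D^j(100D)^{-j}=1/99$.
\end{proof}

The next lemma embeds patterns regardless of where their roots are. Keeping a sequence of vertex sets in reserve, to be used more and more rarely, is a familiar device (see for instance \cite{Nen}). Here we implement it with prices.

\begin{lemma}\label{forth}
Let $\alpha<b'<b$, and let $\eta$ be small in terms of these numbers. For every $c>0$ and every $Y\subseteq[n]$ with $|Y|\ge cn$, whp the following hold in $G_{n,cn^{-\alpha}}$ for all $b$-good patterns $J$ with no root in $Y$.
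\begin{enumerate}[(i)]
\item If $J$ has at most $n/\log n$ free vertices, then it has an embedding with image in $Y$.
\item For every $Z$ with $|Z|\le n/D^2$, some set of free vertices has an embedding with image in $Y$ which clears $Z$ and leaves a $b'$-safe pattern.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=(\alpha+b')/2$, $\rho=(a-\alpha)/4$ and $k=\lceil1/\rho\rceil+1$. Fix $a<a_0<\dots<a_k=b'$ and $a_{k+1}=b$. Put $m_j=\min(n^{j\rho}/2,n/\log n)$. Split $Y$ into nearly equal sets $Y_1,\dots,Y_k$, and expose independent copies $G_1,\dots,G_k$ of $G_{n,cn^{-\alpha}/k}$. A vertex of $Y_j$ has \emph{price} $1/m_j$, and the price of a set is the sum of the prices of its vertices. Write $Y_{\le j}$ and $G_{\le j}$ for the unions of the first $j$ sets and graphs. We prove by induction that whp the following holds.

\begin{quote}
$(\mathrm S_j)$ Let $J$ be an $a_j$-good pattern with at most $m_j$ free vertices. Let $U\subseteq Y_{\le j}$ contain its roots in $Y_{\le j}$ and have price at most $k(k-j+1)$. Then $J$ has an embedding in $G_{\le j}$ whose image lies in $Y_{\le j}\setminus U$ and has price at most $j$.
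\end{quote}

We first claim that $(\mathrm S_j)$ implies the following.

\begin{quote}
$(\mathrm C_j)$ Let $J$ be any $a_{j+1}$-good pattern. Let $U\subseteq Y_{\le j}$ contain its roots in $Y_{\le j}$ and have price at most $k(k-j)$, and let $|Z|\le m_j/D^{3/2}$. Then some set of free vertices has an embedding in $G_{\le j}$, with image in $Y_{\le j}\setminus U$ of price at most $j$, which clears $Z$ and leaves an $a_j$-safe pattern.
\end{quote}

To see this, we embed sets $\emptyset=P_0\subset P_1\subset\cdots$ of free vertices by a map $\phi$. At step $t$, let $S_t$ consist of the unplaced vertices which lie in $Z$ or have a placed neighbour with image in $Z$. Stop if $S_t=\emptyset$. Otherwise let $P_t$ be the set of free vertices in the $a_j$-closure of $P_{t-1}\cup S_t$ together with the roots. Embed $P_t\setminus P_{t-1}$ \emph{as cheaply as possible}, using unused vertices of $Y_{\le j}\setminus U$. Over the roots, $P_t$ has $\delta_{a_j}$-value at most $\sum_i|S_i|\le(D+1)|Z|$. So $|P_t|\le m_j$ by \eqref{eq:slack}.

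Suppose that the first $t-1$ steps were possible and had total price at most $j$. Form a pattern $J_t$ with free vertices $P_t$ as follows: whenever an edge of $J$ joins a vertex of $P_i\setminus P_{i-1}$ to a vertex $y\in P_{i-1}$, replace its end $y$ by the root $\phi(y)$. This pattern is $a_j$-safe, and it is $a_j$-good by the argument for \eqref{eq:inherit}. By $(\mathrm S_j)$ it has an embedding of price at most $j$ which avoids $U\cup\phi(P_{t-1})$. For every $i\le t$, the restriction of this embedding to $P_i\setminus P_{i-1}$ was an available choice at step $i$. So step $t$ is possible, and the total price is still at most $j$. This proves $(\mathrm C_j)$.

Statement $(\mathrm S_0)$ is vacuous. Fix $G_{\le j}$ satisfying $(\mathrm S_j)$, and let $(J,U)$ be one of the $n^{O(m_{j+1})}$ pairs in $(\mathrm S_{j+1})$. Let $\cD$ be the down-set of values of $G_{j+1}$ for which the required embedding does not exist. Suppose that $\P[G_{j+1}\in\cD]\ge\exp(-m_{j+1}n^\rho)$. Lemma \ref{cover} with $\xi=3\rho$ gives a cover $\cC$ with $w_{n^{-a}}(\cC)\le m_jn^{-\rho}$. Take $Z$ from Lemma \ref{complete} and clear it using $(\mathrm C_j)$. Then use Lemma \ref{complete} to map the remaining vertices into $Y_{j+1}\setminus(U\cup Z)$, at a price of at most $1$. The edges used in this last step contain no member of $\cC$, so they form a graph in $\cD$. But they complete the required embedding, a contradiction. A union bound now gives $(\mathrm S_{j+1})$.

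The lemma follows from $(\mathrm S_k)$ and $(\mathrm C_k)$ with $U=\emptyset$.
\end{proof}

For bounded patterns we will need many embeddings rather than one.

\begin{lemma}\label{many}
Let $\eta$ be small in terms of $h$. For every $c>0$ there is $c'>0$ such that, given $Y\subseteq[n]$ with $|Y|\ge cn$, whp the following holds in $G_{n,cn^{-\alpha}}$. Let $J$ be a $b_5$-good pattern with no root in $Y$, split into $m\ge1$ parts, each of which is a union of pieces and has at most $h$ free vertices. Let $|U|\le\min(Dm,|Y|/2)$. Then some part $\tau$ has at least $c'n^{\delta(\tau)}$ embeddings with image in $Y\setminus U$.
\end{lemma}

\begin{proof}
Keep $\Omega(m)$ parts with equal numbers of free vertices and of edges. We may assume that they have edges. Let $\delta_0$ be their common value of $\delta$, and let $N$ be their total number of embeddings in $Y\setminus U$, so $\E N=\Theta(mn^{\delta_0})$. Fix a potential embedding and a nonempty set of its edges, spanning a pattern $\tau'$. There are at most $D^{2h}n^{\delta_{b_5}(\tau')}$ copies of $\tau'$ in $J$. Each gives potential embeddings, sharing exactly these edges with the fixed one, of total conditional probability $O(n^{\delta_0-\delta(\tau')})$. Hence $\bar\Delta=O(\E N\cdot n^{\delta_0}D^{2h}n^{\alpha-b_5})$. By Theorem \ref{janson}, $\P[N\le\E N/2]\le\exp(-D^2m)$, and there are only $n^{O(Dm)}$ choices of $J$ and $U$.
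\end{proof}

\subsection{Duplicating small sets}\label{sec:twin}

Fix $H\in\cH$. Let $A$ be the $b_1$-closure of the set of vertices of degree more than $D$, and let $X=V(H)\setminus A$. By Lemma \ref{sparse}(i), $|A|=O(n/D)$. In this subsection we write, for $\Theta\subseteq X$,
\[
d(\Theta)=\delta_{b_2}(\Theta\mid A),\qquad m(\Theta)=\min_{\emptyset\ne\Theta'\subseteq\Theta}d(\Theta').
\]
With $\eps_0=1-b_2/b_1$ we have $\eps_0|\Theta|\le d(\Theta)\le|\Theta|$, and $m(\Theta)\le1$.

\begin{definition}
A nonempty set $B\subseteq X$ is \emph{duplicable} if $2d(\Theta)-d(\Theta\setminus B)\ge m(\Theta)$ for every nonempty $\Theta\subseteq X$.
\end{definition}

To explain the name, add to $H$ a new copy $B'$ of $H[B]$, whose vertices have the same neighbours outside $B$ as their originals. Let $\pi$ send each vertex of $B'$ to its original and fix all other vertices. If $B$ is duplicable, then in the new graph
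\begin{equation}\label{eq:twin}
\delta_{b_2}(\Sigma\mid A)\ge m(\pi(\Sigma))\qquad\text{for every nonempty }\Sigma\subseteq X\cup B'.
\end{equation}
Indeed, the left side equals $d(\Sigma\setminus B')+d(\pi(\Sigma\setminus B))-d(\Sigma\setminus(B\cup B'))$. If one of the first two sets is empty, the claim is clear. Otherwise apply the definition to the one with the smaller value of $d$.

The averaging step in the next proof is reminiscent of a theorem of Lov\'asz \cite{Lov} comparing the local connectivities of a digraph in the two directions.

\begin{lemma}\label{twins}
There are $c_0>0$ and $s_0$, depending only on $\eps_0$, such that $X$ contains at least $c_0|X|$ disjoint duplicable sets of size at most $s_0$.
\end{lemma}

\begin{proof}
We consider lists $(\Theta_i)$ of nonempty sets with union $X$, and call $\sum_id(\Theta_i)$ the \emph{cost} of the list. The list of singletons has cost at most $|X|$. Given a list of sets of size at most $h$, we will either find $\eps_0|X|/2h$ disjoint duplicable sets of size at most $h$, or lower the cost by $\eps_0^2|X|/16$ while keeping the sizes bounded in terms of $h$ and $\eps_0$. The second outcome can occur at most $16/\eps_0^2$ times, so this proves the lemma.

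Let $Q_i$ be the set of vertices which lie only in $\Theta_i$, and put
\[
E_i=d(\Theta_i)+d(X)-d(X\setminus Q_i)\le2h .
\]
Let $k(y)$ be the maximum of $2$ and the number of sets containing $y$. Expand $\sum_iE_i$ using $d(\Theta)=\sum_{y\in\Theta}d(\{y\})-b_2e(\Theta)$. A vertex $y$ is counted exactly $k(y)$ times. An edge $yz$ is counted once for each $\Theta_i$ containing it and once for each $Q_i$ meeting it, which is at most $\min(k(y),k(z))$ times. Therefore
\[
\sum_iE_i\ge\sum_{j\ge1}d(\{y:k(y)\ge j\})\ge2d(X)\ge2\eps_0|X| .
\]
If $\eps_0|X|/2h$ of the sets $Q_i$ contain a duplicable set, we are done. Otherwise, let $I$ be the set of indices for which $E_i>0$ and $Q_i$ contains no duplicable set. Then $\sum_{i\in I}E_i\ge\eps_0|X|$.

Fix $i\in I$ and put $B_0=Q_i$. As long as $B_{j-1}\ne\emptyset$, choose a set $\Theta_{ij}$ showing that $B_{j-1}$ is not duplicable, and put $B_j=B_{j-1}\setminus\Theta_{ij}$. The set $\Theta_{ij}$ must meet both $B_{j-1}$ and its complement, so there are at most $|Q_i|$ steps. By submodularity,
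\[
d(X\setminus B_j)-d(X\setminus B_{j-1})\le d(\Theta_{ij})-d(\Theta_{ij}\setminus B_{j-1})<m(\Theta_{ij})-d(\Theta_{ij}).
\]
Summing over $j$ gives
\begin{equation}\label{eq:eat}
\sum_j\big(d(\Theta_{ij})-m(\Theta_{ij})\big)\le d(\Theta_i)-E_i .
\end{equation}
In particular $\sum_j|\Theta_{ij}|\le2h/\eps_0$. Each $\Theta_{ij}$ meets either an earlier set $\Theta_{ij'}$ or a set $\Theta_{i'}$ with $i'\ne i$. Choose one such set as its \emph{parent}.

Now discard each $\Theta_i$ with $i\in I$ independently with probability $\sigma=\eps_0/4$. For each discarded set, go through the $\Theta_{ij}$ in order, and merge each into the member of the list which has grown from, or absorbed, its parent. By submodularity this raises the cost by at most $d(\Theta_{ij})-m(\Theta_{ij})$. If the parent was discarded, let $\Theta_{ij}$ start a new member instead, at an extra cost of at most $1$. Finally, add all uncovered vertices as singletons. Each such vertex lay in at least two discarded sets, and there are at most $|X|$ sets $\Theta_{ij}$ in all. So by \eqref{eq:eat} the expected change in cost is at most $-\sigma\eps_0|X|+2\sigma^2|X|=-\eps_0^2|X|/8$. Fix an outcome which does at least as well.

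It remains to control the sizes. For each surviving $\Theta_{i'}$, split the indices $i$ which contribute to it into batches of size $T=\lceil16h/\eps_0^2\rceil$, the last one possibly smaller. Use a separate copy of $\Theta_{i'}$ for each batch. This requires at most $|X|/T$ extra copies, of total cost at most $\eps_0^2|X|/16$. All sets now have size at most $h+2Th/\eps_0$.
\end{proof}

\subsection{Partitioning $H$}\label{sec:par}

We keep $H$, $A$ and $X$. We now split $A$ into layers of small degree, and choose the vertices which will be embedded at random.

\medskip\noindent{\bf Gadgets.} By Lemma \ref{twins}, there are $\Omega(n)$ disjoint duplicable sets whose sizes and degree sums are bounded in terms of the exponents alone. For each of them choose a vertex $x$ of its duplicate. Denote the set by $B_x$, its duplicate by $B_x'$, and the graph $H$ with this one duplicate added by $H_x$. Let $\cX_0$ be the set of these vertices $x$. By \eqref{eq:twin}, $A$ is $b_2$-closed in $H_x$. Closures involving $x$ are taken in $H_x$. The \emph{gadget} of $x$ is
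\[
T_x=\cl_{b_3}\big(A\cup B_x\cup B_x'\cup N(B_x)\big)\setminus A .
\]

\noindent{\bf Layers.} We define a decreasing sequence of $b_1$-closed sets, starting with $A$. Given the current set $A'$, the next one is the $b_1$-closure of the following vertices of $A'$:
\begin{itemize}
\item those of degree more than $D$ in $H[A']$;
\item if $|A'|>n^{2\theta}$, those which have a neighbour in $\cl_{b_3}(A'\cup\{x\})\setminus A'$ for more than $n^{1-\theta}$ elements $x\in\cX_0$.
\end{itemize}
There are $O(|A'|/D)$ vertices of the first kind and $O(n^\theta)$ of the second. So the next set has size at most $|A'|/\sqrt D$, and we reach the empty set. Number the sets as
\[
\emptyset=A_0\subset A_1\subset\dots\subset A_\ell=A,\qquad\ell\le3/\eta .
\]
Let $L_i=A_i\setminus A_{i-1}$, and let $i_0$ be the largest index with $|A_{i_0}|\le n^{2\theta}$. Put
\[
F_i(x)=\cl_{b_3}(A_i\cup\{x\})\setminus A_i,\qquad
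R_i(x)=\cl_{b_3}\big(A_{i-1}\cup(N(F_i(x))\cap L_i)\big)\setminus A_{i-1}\subseteq L_i .
\]
Once $A_i$ is embedded, the possible images of $x$ are governed by $F_i(x)$, and $R_i(x)$ is the part of $L_i$ on which they depend. Note that $F_\ell(x)\subseteq T_x$.

The set $A_{i-1}\cup R_i(x)\cup F_i(x)$ is $b_3$-closed, as one sees by adding first the vertices in $L_i$ and then the others. Hence
\begin{equation}\label{eq:chain}
\begin{gathered}
F_{i-1}(x)\subseteq R_i(x)\cup F_i(x),\\
\delta(R_i(x)\cup F_i(x)\mid A_{i-1})=\delta(R_i(x)\mid A_{i-1})+\delta(F_i(x)\mid A_i).
\end{gathered}
\end{equation}
Moreover,
\[
\delta_{b_3}(F_{i-1}(x)\mid A_{i-1})\ge\delta_{b_3}(F_{i-1}(x)\setminus L_i\mid A_i)\ge\delta_{b_3}(F_i(x)\mid A_i).
\]
As $b_3$ is irrational, equality throughout forces $F_{i-1}(x)=F_i(x)$ and $R_i(x)=\emptyset$. These values lie in a finite set which depends only on the exponents, so the number of $i$ with $R_i(x)\ne\emptyset$ is bounded in terms of the exponents. Thus there is a constant $s\ge2$, \emph{depending only on the exponents}, which bounds $|T_x|$, $|F_i(x)|$ and $\sum_i|R_i(x)|$.

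\medskip\noindent{\bf Clusters.} Let $S^0(x)=\bigcup_iR_i(x)$. For $h<g$, define $S^{h+1}(x)\subseteq A$ layer by layer. Its part in $L_i$ is $\cl_{b_3}(A_{i-1}\cup Q)\setminus A_{i-1}$, where $Q$ consists of the vertices of $L_i$ which lie in $S^h(x)$ or have a neighbour in $T_x\cup(S^h(x)\setminus A_i)$. The size of $S^g(x)$ is bounded in terms of $g$ and the exponents.

Give each vertex of $A$ independently each of the labels $0,\dots,g$ with probability $D^{-2r}$, and otherwise no label. Keep $x\in\cX_0$ if every $y\in S^g(x)$ has the label $\min\{h:y\in S^h(x)\}$, and all labelled vertices within distance $r$ of $y$ in its layer lie in $S^g(x)$. Fix an outcome in which at least $n/D^{C}$ elements are kept, where $C$ does not depend on $\eta$. At the cost of increasing $C$, we may pass to a subset $\cX$ on which $\{i:R_i(x)\ne\emptyset\}$ is constant, and for which the sets $T_x\cap X$ are at pairwise distance more than $r$ in $H[X]$. The latter can be done greedily, since $T_x\cap X$ lies within distance $s$ of $B_x$.

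\begin{lemma}\label{count}
Let $b\in\{b_2,b_3\}$, and let $F$ be a bounded $b$-safe rooted graph with prescribed roots in $A$. The number of $x\in\cX$ for which $H_x[A\cup T_x]$ contains a copy of $F$ meeting $T_x$ is $O(n^{\delta_b(F)})$.
\end{lemma}

\begin{proof}
Let $Q$ and $\Sigma$ be the parts of such a copy in $A$ and in $T_x$. By \eqref{eq:twin} and \eqref{eq:slack}, some nonempty $\Theta\subseteq\pi(\Sigma)$ has $\delta_b(\Theta\mid A)\le\delta_b(\Sigma\mid A)$. It sends no more edges to $A\setminus Q$ than $\Sigma$ does, so $\delta_b(\Theta\mid Q)\le\delta_b(\Sigma\mid Q)$. Replace $\Sigma$ by $\Theta$, with all its edges in $H[Q\cup\Theta]$. This gives a copy in $H$ of one of boundedly many $b$-safe rooted graphs $F'$ with $\delta_b(F')\le\delta_b(F)$. The copy determines $x$, because $\Theta\subseteq T_x\cap X$. Now apply Lemma \ref{sparse}(ii).
\end{proof}

Suppose that $F_{i_0}(x)$ spans an edge or sends one to $A_{i_0}$. Then $\delta_{b_2}(F_{i_0}(x)\mid A_{i_0})\le1-(b_2-b_3)$, and there are $O(n^{2\theta s/b_2})$ choices for its neighbours in $A_{i_0}$. By Lemma \ref{count}, there are at most $n^{1-\theta}$ such $x\in\cX$. We delete them from $\cX$.

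Let $S^h=\bigcup_{x\in\cX}S^h(x)$. Join two vertices of $S^g\cap L_i$ if they are within distance $r$ in $H[L_i]$, and call the resulting components the \emph{clusters} of $L_i$. For a cluster $K$ write $K^h=K\cap S^h$. By the choice of labels, a cluster which meets $S^g(x)$ is contained in it, and then $K^h=K\cap S^h(x)$ is a union of components of $H[S^h(x)\cap L_i]$. Using Lemma \ref{far}, we may summarize the construction as follows.

\begin{enumerate}[(P1)]
\item $|\cX|\ge n^{1-\gamma}$. For $x\in\cX$ we have $F_{i_0}(x)=\{x\}$, and $x$ has no neighbour in $A_{i_0}$.
\item The union of $A$ with any of the sets $T_x\cap X$, $x\in\cX$, is $b_4$-closed in $H$.
\item For each cluster $K$ of $L_i$, the set $A_{i-1}\cup K^h$ is $b_3$-closed. The set $A_{i-1}\cup(S^h\cap L_i)$ is $b_4$-closed in $H[A_i]$.
\item For $h<g$, the neighbours of a vertex of $S^h$ in lower layers lie in $S^{h+1}$. The neighbours of $T_x$ in $A$ lie in $S^1$.
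\item Each $R_i(x)$ is a union of sets $K^0$. For $i>i_0$, each nonempty $K^0\subseteq L_i$ lies in $R_i(x)$ for only $O(n^{1-\theta})$ elements $x\in\cX$.
\end{enumerate}

For the last statement, recall that each component of $R_i(x)$ contains a neighbour of $F_i(x)$.

\subsection{Embedding the vertices of large degree}\label{sec:high}

For each $v\in[n]$ introduce a new vertex $\hat v$. Let $G$ be the random graph on these $2n$ vertices with edge probability $n^{-\alpha}/5$. Put $\lambda=\lceil3/\eta\rceil$, and fix disjoint subsets of $[n]$, called \emph{reserves},
\[
Y^+,\quad Y^-,\quad Y^*,\quad Y_i^j\quad(1\le i\le\lambda,\ 0\le j\le\lambda+1),
\]
each of size $\Omega(n)$ and of total size at most $n/4$.

Call $G$ \emph{typical} if it has the following three properties. It satisfies Theorem \ref{spencer} for all bounded $\alpha$-safe rooted graphs, with each free vertex either unrestricted or assigned to a reserve. It has no bounded subgraph $F$ with $|V(F)|<\alpha e(F)$. Its restriction to $[n]$ satisfies Lemmas \ref{forth} and \ref{many} for each reserve, with $(b,b')=(b_5,b_6)$ and with $h$ the bound on the size of a cluster. Whp $G$ is typical, and this event does not depend on $H$.

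Let $v\in[n]$ have sign $+$ if $v\in Y^+$, and sign $-$ otherwise. A map defined on a subset of $A\cup T_x$ is \emph{$v$-proper} if it sends
\begin{itemize}
\item $x$ to $\hat v$, and the vertices of each $L_i$ into $Y_i^0$;
\item the vertices of $B_x'\setminus\{x\}$ into the set $Y^\pm$ whose sign is opposite to that of $v$;
\item the other vertices of $T_x$ into the set $Y^\pm$ whose sign is that of $v$.
\end{itemize}
For embeddings over a given map, this refers to the new vertices only. The aim of this subsection is the following key lemma.

\begin{lemma}\label{key}
Let $G$ be typical and let $H\in\cH$. There is an embedding $\psi$ of $H[A]$ in $G$, with image in $\bigcup Y_i^j$, which has the following property. For every $U\subseteq[n]$ with $|U|\le n^{1-\theta}$ there are distinct elements $x(v)\in\cX$, $v\in U$, and $v$-proper embeddings $\xi_v$ of $T_{x(v)}$ over $\psi$ with pairwise disjoint images.
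\end{lemma}

From now on $G$ and $H$ are fixed. The \emph{weight} of an embedding of $S$ over an injection of $A'$ is $n^{-\delta(S\mid A')}$. If $S$ is bounded and $A'$ is $\alpha$-closed, then all these embeddings together have weight $O(1)$.

We construct $\psi$ by a random process. Put $\sigma=n^{-2\gamma}$. Given the embedding $\psi_{i-1}$ of $A_{i-1}$, we obtain the embedding $\psi_i$ of $A_i$ in three steps.
\begin{enumerate}
\item For each cluster $K$ of $L_i$ with $K^0\ne\emptyset$, \emph{mark} each embedding of $K^0$ over $\psi_{i-1}$ with image in $Y_i^0$ independently, with probability $\sigma$ times its weight. Two such embeddings \emph{conflict} if they belong to the same cluster or their images meet. Adopt every marked embedding which conflicts with no other marked one.
\item Go through the clusters in order. For the unembedded part of the current cluster, find the first of $Y_i^1,\dots,Y_i^\lambda$ in which its embeddings on unused vertices have total weight at least $c'$, the constant of Lemma \ref{many}. Choose one of these embeddings uniformly at random.
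\item Embed the rest of $L_i$ into $Y_i^{\lambda+1}$ in any way.
\end{enumerate}

The third step is possible by (P3) and Lemmas \ref{sparse}(iii) and \ref{forth}(i). To see that the second is possible, skip any cluster for which it fails, and let $m_j$ count the clusters which pass over the first $j$ reserves. Only $O(m_{j-1})$ vertices of $Y_i^j$ are ever used, so Lemma \ref{many} gives $m_j=O(m_{j-1}/D)$. Hence $m_\lambda=0$. Let $\psi=\psi_\ell$.

If $K$ is a union of boundedly many clusters of $L_i$, then for each map $\omega$ on $K$,
\begin{equation}\label{eq:spread}
\P[\psi|_K=\omega\mid\psi_{i-1}]=O(n^{-\delta(K\mid A_{i-1})}).
\end{equation}
Indeed, $\omega$ determines which parts were embedded in the first step. Their marks are independent, and each choice in the second step has conditional probability at most $1/c'$ times its weight.

We have no control over the third step. The next lemma says that, even so, the images of $S^1$ behave as if they were independent of $G$, as far as upper bounds are concerned.

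\begin{lemma}\label{transfer}
Attach to $H[A_i]$ a set $\Pi$ of at most $\sqrt g$ new vertices, by at most $\sqrt g$ new edges, each of which lies inside $\Pi$ or joins $\Pi$ to $S^1$. Let $N(\Pi)$ be the number of embeddings of $\Pi$ over $\psi_i$ in $G$. Then $\E N(\Pi)=O(n^{\delta(\Pi\mid A_i)})$.
\end{lemma}

\begin{proof}
In the enlarged graph let $C_j=\cl_\alpha(A_j)\setminus A_j$, for $0\le j\le i$. Since
\[
0\ge\delta(C_j\mid A_j)\ge(1-\alpha/b_1)|C_j\setminus\Pi|-\alpha\sqrt g,
\]
we have $|C_j\setminus\Pi|\le g-3$. So there is $1\le h\le g-2$ with $C_j\cap S^{h+1}=C_j\cap S^h$. We claim that $C'=C_j\setminus(\Pi\cup S^h)$ is empty. A vertex of $C'$ has no neighbour in $\Pi$, and by (P4) it has no neighbour in $S^h$ in a higher layer. Adding $C'$ layer by layer from below and using (P3), we get
\[
\delta\big(C'\mid A_j\cup(C_j\setminus C')\big)\ge\sum_m\delta\big(C'\cap L_m\mid A_{m-1}\cup(S^h\cap L_m)\big)\ge0 .
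\]
The closure is the smallest minimizer, so $C'=\emptyset$. Thus $C_j\setminus\Pi\subseteq S^{g-2}$, and all neighbours of $C_j$ in $A_j$ lie in clusters.

Let $M_j$ be the total weight of the embeddings of $C_j$ over $\psi_j$. Let $K$ be the union of the boundedly many clusters of $L_j$ which meet $N(C_j)\cup C_{j-1}$. Then $C_{j-1}\subseteq K\cup C_j$, and $\delta(K\cup C_j\mid A_{j-1})=\delta(K\mid A_{j-1})+\delta(C_j\mid A_j)$. By \eqref{eq:spread}, $\E[M_j\mid\psi_{j-1}]$ is at most a constant times the total weight of the embeddings of $K\cup C_j$ over $\psi_{j-1}$. This is $O(M_{j-1})$, because $A_{j-1}\cup C_{j-1}$ is $\alpha$-closed and $G$ is typical.

For the same reason $N(\Pi)=O(n^{\delta(\Pi\mid A_i)}M_i)$. Finally, $M_0=1$ if $C_0=\emptyset$. Otherwise $\delta(C_0\mid\emptyset)<0$, and so $M_0=0$.
\end{proof}

A \emph{candidate} is an embedding of some $T_x$, $x\in\cX$, over $\psi$. Its \emph{support} consists of $x$ and its image. For distinct $z,z'\in\cX\cup V(G)$ let $M(z,z')$ be the total weight of the candidates whose support contains both, and let $M(z,z)=0$. Put $\kappa=b_3-\alpha$, and fix an even integer $t\ge(s/b_3+1)/\kappa$ depending only on the exponents.

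\begin{lemma}\label{upper}
Whp the following hold for all $i>i_0$ and all distinct $u,u'\in V(G)$.
\begin{enumerate}[(a)]
\item The embeddings of the sets $K^0\subseteq L_i$ over $\psi_{i-1}$ whose image contains $u$ have total weight at most $n^\gamma$.
\item The embeddings of the sets $R_i(x)\cup F_i(x)$ over $\psi_{i-1}$ which send $x$ to $u'$, and whose image contains $u$, have total weight at most $n^{-\theta/2}$.
\item Let $Q$ be a nonempty union of sets $K^0\subseteq L_i$, and let $\zeta$ be an injective extension of $\psi_{i-1}$ to $A_{i-1}\cup Q$. The embeddings over $\zeta$ of the sets $R_i(x)\cup F_i(x)\supseteq Q$ which send $x$ to $u'$ have total weight at most $n^{-\theta/2}$.
\item Every entry of the matrix $M^t$ is at most $n^{\gamma-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be one of these quantities, and let $\mu$ be $1$, $n^{-\theta}$, $n^{-\theta}$ or $n^{-1}$, respectively. We first replace $\psi$ by an arbitrary fixed injection and $G$ by a fresh random graph $G'$ with the same distribution. We claim that
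\begin{equation}\label{eq:fresh}
\E[W\mid\Gamma\subseteq G']=O(\mu)\qquad\text{for every bounded graph }\Gamma .
\end{equation}

Consider $m$ of the sets in question, and their embeddings whose image contains $j$ given vertices. Let $F$ be the rooted graph formed by the preimages of these vertices and of the edges in $\Gamma$. There are boundedly many choices for $F$, including its roots. For each choice and each of the $m$ sets, the expected weight is $O(n^{-\delta(F)})$. So the embeddings with no edge in $\Gamma$ contribute $O(mn^{-j})$.

We always embed over a $b_3$-closed set, so $F$ is $b_3$-safe. If $j\ge1$ or $m=1$, then $F$ occurs in only $O(n^{\delta_{b_3}(F)})$ of the sets, by Lemma \ref{sparse}(ii) in case (a) and by Lemma \ref{count} otherwise. So the embeddings with an edge in $\Gamma$ contribute $O(n^{-\kappa})$. This proves \eqref{eq:fresh} in cases (a) and (b), and by (P5) in case (c).

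In case (d), $W$ is a weighted count of walks $z_0,\xi_1,z_1,\dots,\xi_t,z_t$ with given ends, where the support of the candidate $\xi_j$ contains $z_{j-1}\ne z_j$. We sum over the candidates one at a time, each time adding the edges to $\Gamma$. By the above, the candidates through one given element contribute $O(1)$, and only $O(n^{-\kappa})$ if they must use an edge of $\Gamma$. Those through two given elements with no edge in $\Gamma$ contribute $O(1/n)$.

Suppose that some $\xi_j$ shares no edge with $\Gamma$ or with the other candidates. Summing from both ends of the walk and leaving $\xi_j$ for last, we get $O(1/n)$. For the remaining walks we sum from left to right, and call a candidate \emph{new} if it shares no edge with $\Gamma$ or with an earlier candidate. The new candidates are edge-disjoint, and each shares an edge with one which is not new. A candidate has at most $s/b_3$ edges, so at least $1/\kappa$ candidates are not new. We again get $O(1/n)$, which proves \eqref{eq:fresh}.

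By \eqref{eq:fresh}, $\E W^k=O(\mu^k)$ in $G'$, where $k=\lceil(s+10)/\gamma\rceil$. The quantity $W$ depends on at most $s+2$ vertices of the host. Sum $W^k$ over all choices of these vertices, expand, and group the terms according to which vertices have equal images. We obtain $\sum_\Pi c_\Pi N(\Pi)$, with coefficients $c_\Pi\ge0$ which depend neither on $\psi$ nor on the host. By (P4) and the choice of $g$, each $\Pi$ is as in Lemma \ref{transfer}. The bound in that lemma has the same order as the expectation of $N(\Pi)$ in $G'$. So in our process the sum has expectation $O(n^{s+2}\mu^k)$. By Markov's inequality, with probability $1-O(n^{-8})$ we have $W\le n^\gamma\mu$ for all choices of the host vertices. There are $O(n^2)$ choices for the other parameters.
\end{proof}

\begin{lemma}\label{lower}
Whp, for every $v\in[n]$ the $v$-proper candidates have total weight at least $n^{-3s^2\gamma}$.
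\end{lemma}

\begin{proof}
Fix $v$, and let $\Phi_i$ be the total weight of the $v$-proper embeddings of the sets $F_i(x)$ over $\psi_i$, for $x\in\cX$. By (P1), $\Phi_{i_0}\ge n^{-\gamma}$. Let $i>i_0$, and condition on a map $\psi_{i-1}$ which satisfies (a)--(c) of Lemma \ref{upper} and has $\Phi_{i-1}\ge n^{-\theta/5}$.

A \emph{plan} is a $v$-proper embedding of some $R_i(x)\cup F_i(x)$ over $\psi_{i-1}$. By \eqref{eq:chain} and typicality, the plans have total weight $\Omega(\Phi_{i-1})$. If the sets $R_i(x)$ are empty, this gives $\Phi_i=\Omega(\Phi_{i-1})$.

Otherwise, say that a plan is \emph{marked} if its restrictions to the sets $K^0\subseteq R_i(x)$ are all marked, and let its \emph{value} be $n^{-\delta(F_i(x)\mid A_i)}$. Let $\Sigma_1$ be the total value of the marked plans. Let $\Sigma_2$ be the same sum, with each plan counted once for every marked embedding which conflicts with one of its restrictions. Then $\Phi_i\ge\Sigma_1-\Sigma_2$. By \eqref{eq:chain} and (a),
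\[
\E\Sigma_1=\Omega(\sigma^s\Phi_{i-1})\ge n^{-\theta/4},\qquad\E\Sigma_2=O(\sigma n^\gamma\,\E\Sigma_1)=o(\E\Sigma_1).
\]
Both sums are multilinear polynomials in the marks, and all their derivatives have expectation $O(n^{-\theta/2})$. For $\Sigma_1$ this is (c). In $\Sigma_2$, the terms in which some mark of the plan is differentiated are bounded by (c) and (a). The terms in which only the conflicting mark is differentiated come from plans which use its cluster or one of its vertices. These are bounded by (c) and by (b), respectively. By Theorem \ref{kimvu}, $\Phi_i=\Omega(\sigma^s\Phi_{i-1})$ with probability $1-n^{-\omega(1)}$.

The second case occurs for at most $s$ values of $i$. Hence whp, for every $v$, the assumption on $\Phi_{i-1}$ always holds and $\Phi_\ell=\Omega(n^{-\gamma}\sigma^{s^2})$. Extending from $F_\ell(x)$ to $T_x$ by typicality completes the proof.
\end{proof}

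\begin{proof}[Proof of Lemma \ref{key}]
Fix $\psi$ satisfying Lemmas \ref{upper} and \ref{lower}. For $v\in U$ let $\mathcal L_v$ consist of the supports of the $v$-proper candidates, with $\hat v$ removed, each padded with new vertices to have size $s$. Suppose that the condition of Theorem \ref{ah} fails for $I\subseteq U$. A maximal matching then gives a set $Z\subseteq\cX\cup V(G)$, of size $O(|I|)$, such that for each $v\in I$ the support of every $v$-proper candidate contains both $\hat v\in Z$ and another element of $Z$.

Let $M_Z$ be the restriction of $M$ to $Z$. By Lemma \ref{lower}, $\mathbf 1^{\mathsf T}M_Z\mathbf 1=\Omega(|Z|n^{-3s^2\gamma})$. Since $M_Z$ is symmetric and $t$ is even, convexity and Lemma \ref{upper}(d) give
\[
|Z|^2n^{\gamma-1}\ge\mathbf 1^{\mathsf T}M_Z^t\mathbf 1\ge|Z|\big(\mathbf 1^{\mathsf T}M_Z\mathbf 1/|Z|\big)^t=\Omega(|Z|n^{-3s^2t\gamma}).
\]
So $|I|=\Omega(n^{1-\gamma-3s^2t\gamma})>n^{1-\theta}$, a contradiction. Theorem \ref{ah} now gives the required embeddings.
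\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to a subsequence, we may assume that $p=n^{-a+o(1)}$ for a constant $a\in[0,2]$, since for smaller $p$ only the edgeless graph is concerned. Choose irrational numbers with $a<\alpha<\beta<a+\eps$. It is enough to show that whp $G_{n,n^{-\alpha}}$ is universal for $\cH$.

Let $G$ be as in Section \ref{sec:high}. Form $G^*$ from $G$ by identifying each $\hat v$ with $v$ and deleting loops, and let $W$ be an independent copy of $G_{n,n^{-\alpha}/5}$. Then $G^*\cup W$ can be coupled to lie inside $G_{n,n^{-\alpha}}$. By Lemma \ref{sparse}(i), $\cH$ has $n^{O(n)}$ members. So it suffices to show that for typical $G$ and every $H\in\cH$,
\[
\P\big[G^*\cup W\text{ contains no copy of }H\big]<\exp(-n^{1+\theta}).
\]
Suppose not. By Lemma \ref{cover}, the corresponding down-set of graphs $W$ has a cover $\cC$ with $w_{n^{-b_7}}(\cC)\le n^{1-\theta}$. We embed $H$ in five rounds, in such a way that the edges used outside $G^*$ contain no member of $\cC$. This contradicts the definition of a cover.

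\medskip
{\bf Round 1.} Embed $H[A]$ by the map $\psi$ of Lemma \ref{key}. This leaves a pattern $J$ with free vertices $X$, which is $b_5$-good by Lemma \ref{sparse}(iii). Let $Z$ be given by Lemma \ref{complete}, with $(a,b',b)=(b_7,b_6,b_5)$. Put $U=Z\cap([n]\setminus\psi(A))$, so that $|U|\le|Z|\le n^{1-\theta}$.

{\bf Round 2.} Take $x(v)$ and $\xi_v$, for $v\in U$, from Lemma \ref{key}. Place each set $T_{x(v)}\cap X$ by $\xi_v$. By (P2) the remaining pattern is $b_5$-good, and it has no root in $Y^*$.

{\bf Round 3.} Apply Lemma \ref{forth}(ii) in $Y^*$ to this pattern. The set to be cleared consists of $U$, the unplaced vertices of $X\cap Z$, and the unplaced neighbours of the vertices placed in Round 2. It has size $O(Dn^{1-\theta})\le n/D^2$. We are left with a $b_6$-safe pattern $J'$.

{\bf Round 4.} We now make sure that every vertex of $U$ is used. To \emph{switch} at $v\in U$ means to move each vertex of $B_{x(v)}$ to the image of its duplicate under $\xi_v$, reading $\hat v$ as $v$. All neighbours of $B_{x(v)}$ lie in $A\cup T_{x(v)}$, so this does not change $J'$. Let $\chi(v)=1$ if we switch at $v$, and $\chi(v)=0$ otherwise. Each $v\in U$ is used exactly once provided that:
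\begin{itemize}
\item $\chi(v)=\chi(u)$ if $v\in\xi_u(B_{x(u)})$;
\item $\chi(v)=1-\chi(u)$ if $v\in\xi_u(B'_{x(u)})$;
\item $\chi(v)=0$ if $v$ is the image of any other placed vertex;
\item $\chi(v)=1$ in the remaining case.
\end{itemize}
These cases are exclusive, so there is one equation for each $v$. As $\xi_u$ is $u$-proper, $u$ and $v$ have equal signs in the first case and opposite signs in the second. Put $\chi'(v)=\chi(v)$ if $v$ has sign $+$, and $\chi'(v)=1-\chi(v)$ otherwise. The equation for $v$ then either prescribes $\chi'(v)$ or reads $\chi'(v)=\chi'(u)$. Such a system has a solution: follow the equations from $v$ until a prescribed value is reached, and take the value $0$ if this never happens.

Switch accordingly. The resulting map into $[n]$ is injective, its image contains $U$, and it sends all edges between placed vertices to edges of $G^*$. By Round 3 it clears $Z$ in $J$.

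{\bf Round 5.} Let $Y$ be the set of unused vertices of $[n]$. It is disjoint from $Z$, and its size equals the number of free vertices of $J'$, which is at least $n/2$. By Lemma \ref{complete}, these vertices can be mapped onto $Y$ so that the remaining edges of $H$ contain no member of $\cC$. This is the required embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deg}]
Let $F$ be a $d$-degenerate graph of maximum degree at most $\Delta$, whose components have sizes $v_i\ge2$. It has at most $\sum d(v_i-1)$ edges and at most $\prod n\Delta^{v_i-1}$ automorphisms. So its expected number of copies in $G_{n,p}$ is at least $\prod(np^d/e^2\Delta)^{v_i-1}$. Thus every graph in the family has $p_E\le(e^2\Delta/n)^{1/d}$, and the upper bound follows from Corollary \ref{cor:all}.

For the lower bound, let $p\le(\Delta/n)^{1/d}n^{-\eps}$. If $\Delta\ge\log n$, then the expected number of copies of $K_{d,\Delta}$ is at most $n^d(enp^d/\Delta)^\Delta=o(1)$. Otherwise, the expected number of copies of the $d$-th power of a path on $n$ vertices is $o(1)$.
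\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} R. Aharoni and P. Haxell. Hall's theorem for hypergraphs. \emph{J. Graph Theory} 35, 2000.
\bibitem{ACKRRS} N. Alon, M. Capalbo, Y. Kohayakawa, V. R\"odl, A. Ruci\'nski and E. Szemer\'edi. Universality and tolerance. \emph{Proc. 41st FOCS}, 2000.
\bibitem{CC} M. Campos and X. Cheng. Containers meets Park--Pham. arXiv:2612.07914.
\bibitem{CMMR} M. Campos, P. Morris, R. Morris and O. Riordan. Universality in random graphs via containers. arXiv:2612.11595.
\bibitem{CS} M. Campos and W. Samotij. Towards an optimal hypergraph container lemma. arXiv:2408.06617.
\bibitem{CLZ} A. Cohen Antonir, L. Lichev and M. Zhukovskii. Universality in random graphs via optimal linking systems: trees and beyond. arXiv:2608.06358.
\bibitem{CFNS} D. Conlon, A. Ferber, R. Nenadov and N. \v Skori\'c. Almost-spanning universality in random graphs. \emph{Random Structures Algorithms} 50, 2017.
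\bibitem{DKRR} D. Dellamonica, Y. Kohayakawa, V. R\"odl and A. Ruci\'nski. An improved upper bound on the density of universal random graphs. \emph{Random Structures Algorithms} 46, 2015.
\bibitem{DKP} Q. Dubroff, J. Kahn and J. Park. On the ``second'' Kahn--Kalai conjecture. arXiv:2508.14269.
\bibitem{FKL} A. Ferber, G. Kronenberg and K. Luh. Optimal threshold for a random graph to be 2-universal. \emph{Trans. Amer. Math. Soc.} 372, 2019.
\bibitem{FLN} A. Ferber, K. Luh and O. Nguyen. Embedding large graphs into a random graph. \emph{Bull. Lond. Math. Soc.} 49, 2017.
\bibitem{FN} A. Ferber and R. Nenadov. Spanning universality in random graphs. \emph{Random Structures Algorithms} 53, 2018.
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194, 2021.
\bibitem{Jan} S. Janson. Poisson approximation for large deviations. \emph{Random Structures Algorithms} 1, 1990.
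\bibitem{KK} J. Kahn and G. Kalai. Thresholds and expectation thresholds. \emph{Combin. Probab. Comput.} 16, 2007.
\bibitem{KV} J. H. Kim and V. H. Vu. Concentration of multivariate polynomials and its applications. \emph{Combinatorica} 20, 2000.
\bibitem{Lov} L. Lov\'asz. Connectivity in digraphs. \emph{J. Combin. Theory Ser. B} 15, 1973.
\bibitem{LS} L. Lu and L. Sz\'ekely. Using Lov\'asz Local Lemma in the space of random injections. \emph{Electron. J. Combin.} 14, 2007.
\bibitem{Mon} R. Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356, 2019.
\bibitem{Nen} R. Nenadov. \emph{Ramsey and universality properties of random graphs}. PhD thesis, ETH Z\"urich, 2016.
\bibitem{OAI} OpenAI. The second Kahn--Kalai conjecture. Preprint, github.com/openai/math, 2026.
\bibitem{PP} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.} 37, 2024.
\bibitem{SS} S. Shelah and J. Spencer. Zero-one laws for sparse random graphs. \emph{J. Amer. Math. Soc.} 1, 1988.
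\bibitem{Spe} J. Spencer. Counting extensions. \emph{J. Combin. Theory Ser. A} 55, 1990.
\end{thebibliography}

\end{document}
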